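\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Pic}{Pic}

\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{remark}{Remark}

\title{Existence of infinitely many minimal surfaces of general type on every line $K^2=9\chi-k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

The Chern numbers of a connected minimal complex surface of general type are restricted both by a congruence and by inequalities (see, e.g., \cite{BHPV}). The number $\chi=(c_1^2+c_2)/12$ is an integer, and together with $K^2=c_1^2$ it satisfies
\begin{gather*}
  K^2\ge 1,\qquad \chi\ge 1,\qquad 2\chi-6\le K^2\le 9\chi.
\end{gather*}
Call a pair of integers $(\chi,K^2)$ \emph{admissible} if it satisfies these inequalities, and \emph{realized} if it comes from such a surface. The geography problem asks whether every admissible pair is realized.

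For singular varieties the analogous question was settled by A.~Y.~Buryak (\cite{Buryak}): the characteristic numbers of the Nash bundle can take any values. There one may form disjoint unions, so it is enough to find generators of a semigroup. For connected smooth surfaces the difficulty lies near the Bogomolov--Miyaoka--Yau line $K^2=9\chi$. For an integer $k\ge 0$ consider the line
\begin{gather*}
  \ell_k=\{K^2=9\chi-k\}=\{3c_2-c_1^2=4k\}.
\end{gather*}
U.~Persson (\cite{Persson}) realized nearly all admissible pairs with $K^2\le 8\chi$. Z.~Chen (\cite{Chen1,Chen2}, see also \cite[VII.8]{BHPV}) proved that every admissible pair is realized, except possibly on finitely many lines $\ell_k$, all with $k\le 347$. The line $\ell_0$ is filled by unramified covers of the surface of D.~Cartwright and T.~Steger (\cite{CS}). Recently C.~Rito and X.~Roulleau (\cite{RR}) used the same surface to obtain an infinite sequence on $\ell_{18}$. We treat all the lines $\ell_k$.

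\begin{theorem}\leavevmode
\begin{enumerate}
\item Every line $\ell_k$, $k\ge 1$, contains infinitely many realized pairs. More precisely, for any $n>1$ prime to $42$ there is a smooth connected projective surface with ample canonical class such that
\begin{gather*}
  \chi=\frac{k(n^2-1)}{3},\qquad K^2=9\chi-k.
\end{gather*}
\item There is a constant $C$ such that every pair of integers with
\begin{gather*}
  8\chi+C\le K^2\le 9\chi-13
\end{gather*}
is realized. In particular, for any $k\ge 13$ all but finitely many admissible pairs on $\ell_k$ are realized.
\item For $k=3$ and for $6\le k\le 12$, the values of $\chi$ realized on $\ell_k$ contain an infinite arithmetic progression with difference $5$.
\end{enumerate}
\end{theorem}

Part 1 shows that there is no gap in the Bogomolov--Miyaoka--Yau inequality. The difference $3c_2-c_1^2$ takes its least possible positive value $4$, and every other positive multiple of $4$, on minimal surfaces with arbitrarily large $c_2$. We know of no earlier examples with unbounded $\chi$ on $\ell_1$. Part 2 and Chen's theorem imply that \emph{all but finitely many admissible pairs with $K^2\le 9\chi-13$ are realized}. So, up to a finite set, the geography problem is reduced to the twelve lines $\ell_1,\ldots,\ell_{12}$.

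For part 1 we use the four elliptic curves of F.~Hirzebruch (\cite{Hirzebruch}). His covers branched along them have $c_2=n^7$ and $k=n^5$. Other sequences with $c_1^2/c_2\to 3$ were studied in \cite{RU,SU}. The new point is to choose the multiplicities of the branch curves on a conic modulo $n$, which makes an isogeny of degree $n$ sufficient. The analogous double covers, with $\chi=1$ and $K^2=8$, were found by F.~Polizzi, C.~Rito and X.~Roulleau (\cite{PRR}).

For parts 2 and 3 we use families of curves $y^5=x^3+px+q$. Curves of this form fibre the ball quotients with $K^2=45$ studied by M.-N.~Ishida (\cite{Ishida}) and by I.~Bauer and F.~Catanese (\cite{BC}, see also \cite{BSS}). The idea of changing the base of a fibred ball quotient is due to A.~Sommese (\cite{Sommese}) and was also used by Chen. In our families each exceptional fibre makes a small fixed contribution to $k$. Hence we can argue with a semigroup, as in \cite{Buryak}, inside one connected surface.

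The base curves will be provided by the next lemma. Its proof follows the counting method of M.~Liebeck and A.~Shalev (\cite{LiS}). By $|I|$ we denote the sum of the parts of a partition $I$.

\begin{lemma}\label{hurwitz}
Let $m_1,m_2,m_3$ be positive integers with $\kappa=1-\sum 1/m_i>0$. Let $I_i$ be a partition, possibly empty, with no part equal to $m_i$. For $d$ satisfying $d\equiv|I_i|\pmod{m_i}$, $i=1,2,3$, let $C_i\subset S_d$ be the class of permutations whose cycle type is $I_i$ completed by parts equal to $m_i$. If $d$ is large enough and the product of the signs of the three classes is $1$, then there are $\sigma_i\in C_i$ with $\sigma_1\sigma_2\sigma_3=1$ which generate a transitive subgroup.
\end{lemma}
\begin{proof}
We use two results on the irreducible characters $\psi$ of $S_q$ as $q\to\infty$. If $\sigma$ has a bounded number of cycles of length less than $m$, then $|\psi(\sigma)|\le\psi(1)^{1/m+o(1)}$ uniformly in $\psi$ (M.~Larsen and A.~Shalev, \cite{LaS}). For any $\varepsilon>0$ the sum of $\psi(1)^{-\varepsilon}$ over all $\psi$ with $\psi(1)>1$ tends to zero (\cite{LiS}).

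Let $I'=(I_1',I_2',I_3')$, where $I_i'$ consists of some of the parts of $I_i$. Let $q\ge 1$ be such that the numbers $q_i=(q-|I_i'|)/m_i$ are nonnegative integers. Denote by $H(q,I')$ the number of triples in $S_q$ with product $1$ whose cycle types are $I_i'$ completed by $q_i$ parts $m_i$. The Frobenius formula gives
\begin{gather*}
  \frac{H(q,I')}{q!}=\frac{W(q,I')}{z(I')}\sum_\psi\frac{\psi(\sigma_1)\psi(\sigma_2)\psi(\sigma_3)}{\psi(1)},\qquad
  W(q,I')=\frac{q!}{\prod_i m_i^{q_i}q_i!}.
\end{gather*}
Here the $\sigma_i$ have the given types and $z(I')$ is a positive integer independent of $q$. For large $q$ each term of the sum is at most $\psi(1)^{-\kappa/2}$ in absolute value. Hence the sum is bounded, and it tends to $2$ when the product of the signs is $1$. There are finitely many $I'$. So there are constants $\gamma_1,\gamma_2>0$ such that
\begin{gather*}
  H(q,I')\le\gamma_1\,q!\,W(q,I'),\qquad H(d,I)\ge\gamma_2\,d!\,W(d,I)
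\end{gather*}
for all $q,I'$ and all large $d$ as in the statement.

An intransitive triple in $S_d$ preserves a subset of size $q$, where $1\le q\le d/2$. This subset divides the parts of $I$ into $I'$ and $I''$. For given $q$ and $I'$ the number of such triples is at most $\binom dq H(q,I')H(d-q,I'')$. Put $d_i=(d-|I_i|)/m_i$. The proportion of these triples among all $H(d,I)$ triples is then bounded by a constant times
\begin{gather*}
  \frac{W(q,I')W(d-q,I'')}{W(d,I)}=\binom dq^{-1}\prod_{i=1}^3\binom{d_i}{q_i}\le\binom dq^{-\kappa}.
\end{gather*}
The last step uses $\binom{d_i}{q_i}^{m_i}\le\binom{m_id_i}{m_iq_i}\le\binom dq$, which holds because $m_iq_i\le q$ and $m_i(d_i-q_i)\le d-q$. Since $\binom dq\ge(d/q)^q\ge 2^q$, the sum of $\binom dq^{-\kappa}$ over $1\le q\le d/2$ tends to zero by dominated convergence. Thus for large $d$ most triples are transitive.
\end{proof}

\begin{proof}[Proof of the Theorem]
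For a surface $X$ put
\begin{gather*}
  k[X]=9\chi-K^2=c_2-3\chi,\qquad \tau[X]=K^2-8\chi=4\chi-c_2.
\end{gather*}
These numbers determine the pair $(\chi,K^2)$, because $\chi=k+\tau$ and $K^2=8k+9\tau$. We need two series of surfaces.

\begin{lemma}\label{cyclic}
For any $n>1$ prime to $42$ there is a smooth connected projective surface $X_n$ with ample canonical class such that
\begin{gather*}
  c_2[X_n]=n^2,\qquad c_1^2[X_n]=3n^2-4,\qquad b_1(X_n)>0.
\end{gather*}
\end{lemma}

\begin{lemma}\label{fibred}
For any integers $u,v,w,r\ge 0$ there is a number $l_0$ with the following property. Let $l\ge l_0$, $s\ge 0$ and $k$ be integers such that
\begin{gather}\label{cost}
  27u+58v+56w+45r+30s=20k.
\end{gather}
Then there is a connected minimal surface $X$ of general type with
\begin{gather*}
  k[X]=k,\qquad \tau[X]=5l-c,\qquad\text{where}\quad c=\frac{23u+32v+44w+45r}{10}.
\end{gather*}
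\end{lemma}

We postpone the two constructions and first show that they suffice.

The surface $X_n$ has $\chi=(n^2-1)/3$ and $k[X_n]=1$. Since $b_1(X_n)>0$, it has a connected unramified cover of any degree $k$. The canonical class of the cover is ample, and its Chern numbers are $k$ times those of $X_n$. This gives part 1.

The following table lists solutions $(u,v,w,r,s)$ of (\ref{cost}) and their values of $c$.
\begin{center}
\begin{tabular}{cc|cc|cc}
$k=13$ & $c$ & $k=14$ & $c$ & $k=15$ & $c$\\ \hline
$(2,2,0,2,0)$ & $20$ & $(1,1,0,1,5)$ & $10$ & $(0,0,0,0,10)$ & $0$\\
$(0,1,2,2,0)$ & $21$ & $(2,1,3,0,0)$ & $21$ & $(5,0,0,1,4)$ & $16$\\
$(0,1,2,0,3)$ & $12$ & $(0,0,5,0,0)$ & $22$ & $(0,0,0,6,1)$ & $27$\\
$(2,0,1,2,2)$ & $18$ & $(4,0,2,0,2)$ & $18$ & $(0,0,0,4,4)$ & $18$\\
$(2,0,1,0,5)$ & $9$  & $(1,1,0,3,2)$ & $19$ & $(0,0,0,2,7)$ & $9$
\end{tabular}
\end{center}
For each of the three values of $k$, the number $c$ runs through all residues modulo $5$. Replacing $s$ by $s+2$ increases $k$ by $3$ and changes neither $c$ nor $l_0$. Let $C$ be the maximum of $5l_0-c$ over the fifteen entries. By Lemma \ref{fibred}, every pair $(k,\tau)$ with $k\ge 13$ and $\tau\ge C$ is realized. This is part 2.

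Finally, $(0,0,0,0,2)$, $(2,0,1,0,1)$ and $(1,1,0,1,1)$ solve (\ref{cost}) for $k=3$, $7$ and $8$. Increasing $s$ by even numbers, we get a solution for every $k\ge 6$. Part 3 follows by varying $l$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{cyclic}]
We begin with the multiplicities of the branch curves.

\begin{lemma}\label{conic}
If $n$ is prime to $42$, there are positive integers $a_1,\ldots,a_4$ prime to $n$ such that
\begin{gather*}
  \sum_i a_i\equiv 0\pmod n,\qquad \sum_{i<j}a_ia_j\equiv 0\pmod n.
\end{gather*}
\end{lemma}
\begin{proof}
By the Chinese remainder theorem we may assume that $n$ is a power of a prime $p$, where $p=5$ or $p\ge 11$. The four numbers
\begin{gather*}
  x+y+z,\qquad x-y-z,\qquad -x+y-z,\qquad -x-y+z
\end{gather*}
have sum $0$, and the sum of their pairwise products is $-2(x^2+y^2+z^2)$. The conic $x^2+y^2+z^2=0$ is smooth over $\F_p$, so its points lift modulo $n$. It remains to find an $\F_p$-point outside the four lines $x\pm y\pm z=0$. The conic has $p+1$ points, and at most $8$ of them lie on these lines. This settles the case $p\ge 11$. For $p=5$ take $(x,y,z)=(0,1,2)$.
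\end{proof}

Let $\zeta=e^{\pi i/3}$, $E=\C/\Z[\zeta]$ and $A=E\times E=\C^2/\Lambda$. Let $T_1,\ldots,T_4\subset A$ be the kernels of the homomorphisms $A\to E$ given by
\begin{gather*}
  z_1,\qquad z_2,\qquad z_1-z_2,\qquad z_1-\zeta z_2.
\end{gather*}
The numbers $\zeta$ and $1-\zeta$ are units in $\Z[\zeta]$, so any two of these homomorphisms define an isomorphism $A\to E\times E$. Hence the $T_i$ are elliptic curves, and any two of them meet only at the origin, transversally.

Regard the class $\theta=\sum a_i[T_i]\in H^2(A,\Z)$ as an alternating form on $\Lambda$. In a suitable basis $\lambda_1,\mu_1,\lambda_2,\mu_2$ of $\Lambda$ we have
\begin{gather*}
  \theta=d_1\,\lambda_1^*\wedge\mu_1^*+d_2\,\lambda_2^*\wedge\mu_2^*,\qquad
  \pm d_1d_2=\tfrac12\theta^2=\sum_{i<j}a_ia_j.
\end{gather*}
By Lemma \ref{conic} we can write $n=n_1n_2$ with $n_1\mid d_1$ and $n_2\mid d_2$. The sublattice $\Lambda'$ with the basis $n_2\lambda_1,\mu_1,n_1\lambda_2,\mu_2$ has index $n$, and the restriction of $\theta$ to it is divisible by $n$. Let $A'=\C^2/\Lambda'$ and let $\varphi\colon A'\to A$ be the natural isogeny of degree $n$. The class $\varphi^*\theta/n$ is integral and of type $(1,1)$, and the group $\Pic^0(A')$ is divisible. Therefore the divisor $\varphi^*\sum a_iT_i$ is divisible by $n$ in $\Pic(A')$.

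Let $\rho\colon Y\to A'$ be the blow-up of the $n$ points of $\ker\varphi$, and let $R$ be the sum of the exceptional curves. Let $D_i$ be the strict transform of $\varphi^{-1}(T_i)$ and put $D=\sum D_i$. The divisor $D$ is a disjoint union of smooth elliptic curves. Writing $e$ for the topological Euler characteristic, we have
\begin{gather*}
  e(Y)=n,\qquad K_Y=R,\qquad R^2=-n,\qquad R\cdot D=4n,\qquad D^2=-4n.
\end{gather*}
Since $n$ divides $\sum a_i$, the divisor
\begin{gather*}
  \sum a_iD_i=\rho^*\varphi^*\sum a_iT_i-\Bigl(\sum a_i\Bigr)R
\end{gather*}
is divisible by $n$ in $\Pic(Y)$. Let $\pi\colon X_n\to Y$ be the normalization of a corresponding cyclic cover of degree $n$. The divisor $D$ is smooth and the $a_i$ are prime to $n$. So $X_n$ is smooth and connected, and $\pi$ is totally ramified over $D$ and unramified elsewhere. As $e(D)=0$, we get $c_2[X_n]=n\,e(Y)=n^2$. The canonical class of $X_n$ is numerically equal to $\pi^*M$, where $M=R+\frac{n-1}{n}D$. Hence
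\begin{gather*}
  c_1^2[X_n]=nM^2=-n^2+8n(n-1)-4(n-1)^2=3n^2-4.
\end{gather*}

Let us check that $M$ is ample. Its degree on a component of $R$ is $3-4/n>0$. A component $D'$ of $D$ meets $R$ in $m\ge 1$ points and has $(D')^2=-m$, so $M\cdot D'=m/n>0$. Any other irreducible curve in $Y$ maps onto a curve in $A$, which meets the ample divisor $\sum T_i$. Therefore it meets $R\cup D$, and $M$ has positive degree on it. Since $M^2>0$, the Nakai--Moishezon criterion applies. The map $\pi$ is finite, so the canonical class of $X_n$ is ample. Finally, $b_1(X_n)>0$ because $X_n$ maps onto $A$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{fibred}]
Put
\begin{gather}\label{dN}
  d=30l-6w-15r,\qquad N=3l-\frac{u+4v+8w+15r}{10},
\end{gather}
so that $d=10N+u+4v+2w$. We first construct a smooth connected projective curve $B$ and a map $J\colon B\to\P^1$ of degree $d$ with the following ramification.
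\begin{itemize}
\item All zeros of $J$ have order $3$.
\item The function $J-1$ has $r$ simple zeros, and its other zeros have order $2$.
\item The function $J$ has $u$ poles of order $1$, $v$ poles of order $4$, $w$ poles of order $2$ and $N$ poles of order $10$.
\item There are exactly $s$ other ramification points, and they are simple.
\end{itemize}
By the Riemann--Hurwitz formula, the genus $h$ of $B$ has to satisfy
\begin{gather}\label{genus}
  2h-2=\frac d6-\frac r2-N-u-v-w+s=2l+s-\frac{9u+6v+12w+15r}{10}.
\end{gather}
Using (\ref{cost}) we can rewrite these formulas as
\begin{align*}
  N&=3l-6k+8u+17v+16w+12r+9s,\\
  2h-2&=2l+6k-9u-18v-18w-15r-8s.
\end{align*}
Moreover, (\ref{cost}) implies that $u+r$ is even. Thus $N$ and $h$ are integers. We also have $3\mid d$ and $d\equiv r\pmod 2$.

Apply Lemma \ref{hurwitz} with $(m_1,m_2,m_3)=(3,2,10)$, $I_2=(1^r)$ and $I_3=(1^u,4^v,2^w)$. Take $I_1$ empty if $s$ is even and $I_1=(6)$ if $s$ is odd. The sign condition holds because $h$ is an integer. If $s$ is odd, write $\sigma_1$ as the product of a transposition and a permutation with all cycles of length $3$. Then append an even number of copies of one transposition, so that there are $s$ transpositions in all. The product of the resulting permutations is still $1$, and they act transitively. The Riemann existence theorem gives $B$ and $J$ for all $l\ge l_0$, where $l_0$ depends only on $u,v,w,r$. By (\ref{genus}) we may also assume that $h\ge 2$.

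Next we write down an equation. Let $G$ be the divisor on $B$ with multiplicity $6$ at the $w$ double poles of $J$ and multiplicity $15$ at the $r$ simple zeros of $J-1$. There are effective divisors $G_2,G_3$ such that
\begin{gather*}
  J^*(0)+G=3G_2,\qquad J^*(1)+G=2G_3.
\end{gather*}
Both $3G_2$ and $2G_3$ are linearly equivalent to the divisor $J^*(\infty)+G$ of degree $30l$. The degree of $G_3-G_2$ is $5l$, so there is a line bundle $L$ of degree $l$ with $L^5\cong\cO_B(G_3-G_2)$. Then $L^{10}\cong\cO_B(G_2)$ and $L^{15}\cong\cO_B(G_3)$. Let $\Delta\in H^0(L^{30})$ be a section with divisor $J^*(\infty)+G$. Choose $g_2\in H^0(L^{10})$ and $g_3\in H^0(L^{15})$ with divisors $G_2$ and $G_3$, scaled so that
\begin{gather*}
  g_2^3=J\Delta,\qquad g_3^2=(J-1)\Delta.
\end{gather*}
Then $g_2^3-g_3^2=\Delta$.

Let $P\to B$ be the ruled surface obtained by adding a section at infinity $\Sigma$ to the total space of $L^5$. Let $x$ and $y$ be the fibre coordinates on $L^5$ and $L^3$. Define $X_0$ to be the normal cyclic cover of $P$ given by
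\begin{gather}\label{family}
  y^5=x^3-3g_2x+2g_3.
\end{gather}
Over $P\setminus\Sigma$ it is the hypersurface (\ref{family}) itself, since this hypersurface has isolated singularities. The cubic has a pole of order $3$ along $\Sigma$, and its zeros do not meet $\Sigma$. So the map $X_0\to B$ is smooth at the points over $\Sigma$. The fibres over the points with $\Delta\ne 0$ are cyclic covers of $\P^1$ totally ramified at four points. They are smooth connected curves of genus $4$. Let $X\to X_0$ be the minimal resolution.

The direct image of $\cO_{X_0}$ on $P$ is
\begin{gather*}
  \bigoplus_{j=0}^4\cO_P(-b_j\Sigma)\otimes L^{-3j},\qquad b_j=\lceil 3j/5\rceil=0,1,2,2,3.
\end{gather*}
We have $\Sigma^2=-5l$. By the Riemann--Roch theorem, the Euler characteristic of the $j$-th summand is $(b_j-1)(h-1+3jl-\frac52b_jl)$. Adding these numbers we obtain
\begin{gather}\label{chi0}
  \chi(\cO_{X_0})=14l+3(h-1).
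\end{gather}

It remains to study the fibres over the zeros of $\Delta$. Each of these fibres of $X_0$ has one singular point. Let $p_g$ be the geometric genus of the germ of $X_0$ at this point, and let $F$ be the corresponding fibre of $X$.

\begin{lemma}\label{local}
No fibre of $X\to B$ contains a smooth rational curve with self-intersection $-1$. The numbers $p_g$ and $e(F)$ are as follows.
\begin{center}
\upshape
\begin{tabular}{cl|c|c|c|c}
& point of $B$ & number & orders of $g_2,g_3,\Delta$ & $p_g$ & $e(F)$\\ \hline
(a) & pole of order $1$ & $u$ & $0,0,1$ & $0$ & $-2$\\
(b) & pole of order $4$ & $v$ & $0,0,4$ & $1$ & $0$\\
(c) & pole of order $10$ & $N$ & $0,0,10$ & $4$ & $-5$\\
(d) & pole of order $2$ & $w$ & $2,3,8$ & $3$ & $0$\\
(e) & simple zero of $J-1$ & $r$ & $5,8,15$ & $6$ & $0$
\end{tabular}
\end{center}
\end{lemma}
\begin{proof}
The orders are read off from the divisors above. Let $t$ be a local parameter on $B$ and let $F_0$ be the fibre of $X_0$ over $t=0$. It is reduced and irreducible.

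In cases (a), (b), (c) the cubic has a double root and a simple root at $t=0$. The normalization of $F_0$ has genus $2$ and maps bijectively onto $F_0$, so $e(F_0)=-2$. In suitable local coordinates $X_0$ is given by $y^5=x^2+t^m$, where $m$ is the order of the pole. In case (a) this germ is smooth, and there is nothing more to prove.

In cases (d), (e) the curve $F_0$ is $y^5=x^3$, so $e(F_0)=2$. In case (d) the right-hand side of (\ref{family}) equals $t^3g(x/t)$. Here $g$ is a cubic with a double and a simple root at $t=0$, and its discriminant has order $2$. Hence $g(\xi)=(\xi-\xi_1)((\xi-\xi_0)^2-\alpha t^2)$, where $\xi_0,\xi_1,\alpha\in\C\{t\}$, and both $\alpha$ and $\beta=\xi_0-\xi_1$ are units. Take $x-t\xi_0$ as a new coordinate $x$. We arrive at the following equations, in which $\alpha,\beta$ are units of $\C\{t\}$.
\begin{center}
\begin{tabular}{cl|c|c}
& equation & weights $\omega_x,\omega_y,\omega_t$ & $\delta$\\ \hline
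(b) & $y^5=x^2+t^4$ & $2,1,1$ & $4$\\
(c) & $y^5=x^2+t^{10}$ & $5,2,1$ & $10$\\
(d) & $y^5=(x+\beta t)(x^2-\alpha t^4)$ & $2,1,1$ & $5$\\
(e) & $y^5=x^3+\alpha t^5x+\beta t^8$ & $5,3,2$ & $15$
\end{tabular}
\end{center}
Let $f_0$ be the part of the equation of the lowest weight; this weight is $\delta$. Let $X'\to X_0$ be the weighted blow-up with the indicated weights. Its exceptional curve is
\begin{gather*}
  Z=\{f_0=0\}\subset\P(\omega_x,\omega_y,\omega_t),\qquad Z^2=-\frac{\delta}{\omega_x\omega_y\omega_t}.
\end{gather*}
In all four cases the weights are pairwise coprime and $f_0$ has no multiple factors. In cases (c), (d), (e) the singularity of $f_0$ is isolated, so $X'$ can be singular only at the singular points of the weighted projective plane.

In case (b) we have $Z=\{x^2+t^4=0\}$. It consists of two smooth rational curves, which avoid $(1:0:0)$ and meet only at $(0:1:0)$. Near the latter point we put $x=y^2x'$ and $t=yt'$, and $X'$ is given by $y=(x')^2+(t')^4$. So $X'$ is smooth. The two curves have intersection number $2$, and each has self-intersection $-3$. Thus $e(F)=e(F_0)-1+3=0$.

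In case (c) the curve $Z$ is smooth of genus $2$ and avoids the singular points of $\P(5,2,1)$. So $X'$ is smooth and $e(F)=e(F_0)-1-2=-5$.

In case (d) the chart $t=1$ of $Z$ is the curve $y^5=\beta(0)(x^2-\alpha(0))$ of genus $2$. In case (e) the curve $Z$ is the quotient of the genus $4$ curve $y^5=x^3+\alpha(0)x$ by the involution $(x,y)\mapsto(-x,-y)$. This involution has two fixed points, so $Z$ again has genus $2$. In both cases $Z$ contains exactly one singular point of the weighted plane, namely $(1:0:0)$ in case (d) and $(0:0:1)$ in case (e). There the ambient space is $\C^3/\{\pm1\}$, so $X'$ has an ordinary double point. The exceptional set in $X$ consists of the strict transform $\widetilde Z$ of $Z$ and a $(-2)$-curve meeting it transversally at one point. Thus $e(F)=e(F_0)-1-1=0$.

In these two cases we must also check that the strict transform $\widetilde F_0$ of the rational curve $F_0$ is not a $(-1)$-curve. The number $\widetilde Z^2=Z^2-\frac12$ equals $-3$ in case (d) and $-1$ in case (e). So $K_X\cdot\widetilde Z$ equals $5$ and $3$ respectively. The multiplicity of $\widetilde Z$ in $F$ is $\omega_t$, and $K_X\cdot F=6$. Therefore $K_X\cdot\widetilde F_0=6-\omega_tK_X\cdot\widetilde Z$ equals $1$ in case (d) and $0$ in case (e). This proves the first assertion of the lemma.

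Let us compute $p_g$. Let $\Omega$ be a local generator of the dualizing sheaf of $X_0$. The number $p_g$ is the colength of the ideal of functions $f$ such that $f\Omega$ is regular on $X$ (\cite{Laufer}). Ordinary double points impose no conditions, so regularity can be tested on $X'$. Put $\nu=\delta-\omega_x-\omega_y-\omega_t$. By the adjunction formula, $\Omega$ has a pole of order $\nu+1$ along $Z$. The graded ring of the weight filtration on the local ring of $X_0$ is $\C[x,y,t]/(f_0)$. It is reduced, so this filtration coincides with the filtration by the order of vanishing along $Z$. As $\nu<\delta$, the number $p_g$ is the number of monomials of weight at most $\nu$. These monomials are
\begin{gather*}
  \text{(b) } 1;\qquad \text{(c) } 1,t,t^2,y;\qquad \text{(d) } 1,t,y;\qquad \text{(e) } 1,t,t^2,y,yt,x.
\end{gather*}
This gives the values in the table.
\end{proof}

Since $h\ge 2$, every rational curve in $X$ lies in a fibre. So $X$ is minimal by Lemma \ref{local}. It is of general type because both the base and the general fibre have genus at least $2$ (\cite[III.18]{BHPV}). A smooth fibre has Euler characteristic $-6$. From (\ref{chi0}) and Lemma \ref{local} we get
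\begin{align*}
  \chi(\cO_X)&=\chi(\cO_{X_0})-\sum p_g=14l+3(h-1)-4N-v-3w-6r,\\
  c_2[X]&=-6\,e(B)+\sum(e(F)+6)=12(h-1)+N+4u+6v+6w+6r.
\end{align*}
Therefore
\begin{align*}
  k[X]&=3(h-1)-42l+13N+4u+9v+15w+24r,\\
  \tau[X]&=56l-17N-4u-10v-18w-30r.
\end{align*}
Substitute (\ref{dN}) and (\ref{genus}). The parameter $l$ cancels in the first formula, and we obtain
\begin{gather*}
  k[X]=\frac{27u+58v+56w+45r+30s}{20},\qquad
  \tau[X]=5l-\frac{23u+32v+44w+45r}{10}.
\end{gather*}
Lemma \ref{fibred} is proved.
\end{proof}

\begin{remark}
The Theorem does not settle the whole geography problem. We have not computed the constant $C$, and on the lines $\ell_1,\ldots,\ell_{12}$ we obtain only some of the pairs. For $k=1,2,4,5$ the values of $\chi$ that we construct have density zero. We do not know whether the realized pairs on the line $K^2=9\chi-1$ have positive density.
\end{remark}

\end{document}
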